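# Ground state stability of the four-dimensional toric code: An approach by inner entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** At low temperature, the four-dimensional toric code is known to store quantum information for an exponentially long time when its excitations start in thermal equilibrium. Whether the same holds for a start in a ground state, under the usual single-qubit thermal dynamics, has been an open problem. We prove that it does. On a torus of side $L$, the encoded state can be recovered at all times up to $e^{\beta L/40}$, and the system reaches the Gibbs state of its logical sector in time $L^{o(1)}$. Both statements follow from results on the plaquette-flip dynamics of loops, which hold in every dimension and use no monotonicity. The main tool is an "inner" relative entropy, for which the large loops are frozen. It obeys a logarithmic Sobolev inequality whose constant is subexponential in the size of the remaining loops. An induction over scales then shows that the relative entropy per unit volume decays faster than any power of time.

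## 1. Introduction

A quantum memory is called self-correcting if it retains its content in contact with a cold heat bath, without outside intervention. The standard example is the four-dimensional toric code of Dennis, Kitaev, Landahl and Preskill [5]. Its excitations are closed loops whose energy equals their length, and a logical error requires a loop comparable in size to the system. Such loops are exponentially rare at low temperature. Using this, Alicki, Horodecki, Horodecki and Horodecki [1] proved that the memory time is exponential in the side length $L$; see also [3].

These results assume that the loops are in equilibrium at time zero. Information, however, is encoded in a ground state, which has no loops. The equilibrium bound cannot be transferred to this initial condition by conditioning: the absence of loops has probability $e^{-\Theta(L^4)}$, whereas a dangerous loop has probability $e^{-\Theta(L)}$. One has to exclude that the excess free energy of the ground state, which is proportional to the volume, gets concentrated into one long loop.

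For the Ising model, monotonicity excludes this. It underlies the results of Gheissari and Sinclair [11] and Gheissari and Sly [12] on convergence within a phase. Gheissari, Sly and Sohn [13] treat the Potts model on random regular graphs by comparison with a monotone process. No such comparison is known for the toric code. The closest earlier work is that of Bergamaschi, Gheissari and Liu [2]. They construct a modified dynamics, with updates of polylogarithmic size, that takes a ground state to the Gibbs state of its logical sector. For the single-qubit dynamics, they state as open problems both this convergence and the more basic *ground state stability*, that is, the survival of the logical information.

We prove ground state stability, and convergence in time $L^{o(1)}$. Our main tool resembles, and is named after, a device that Georgii, Schreiber and Thäle [10] use for branching random tessellations, and which goes back to Föllmer and Snell [8]. They measure relative entropy per unit volume only for the cells that fit into a window, and condition on the others. We condition similarly, by size, with loops in place of cells. The loops that are too large to have relaxed by a given time are frozen, and the others form a dilute gas whatever the frozen ones are. This leads to three results.

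- The inner entropy is bounded by the Dirichlet form of the dynamics, up to a small error per unit volume. If loops of total length at most $s$ are left free, the constant is $\exp(C\beta s^{1-\delta})$. It is essential that this grows more slowly than the inverse Peierls weight $e^{\beta s}$.
- From a ground state, or from a ground state with sparse errors, the relative entropy per unit volume decays faster than any power of time, uniformly in $L$, for times up to $L$.
- With overwhelming probability no logical error occurs before time $e^{\beta L/40}$.

Section 2 sets up the model and the entropies, and Section 3 states the results. The main ones are Theorems 3.3 and 3.4. Section 4 contains the proofs.

## 2. Preliminaries

### 2.1. Loops and their dynamics

Let $d\ge2$, $L\ge3$ and $\mathbb T=(\mathbb Z/L\mathbb Z)^d$, viewed as a cubical complex. Distances refer to the maximum norm unless stated otherwise. Sets of cells are added modulo 2, and $\partial$ is the boundary operator.

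A *cycle* is a set $\xi$ of edges with $\partial\xi=0$. We write $|\xi|$ for its number of edges and $[\xi]$ for its vertex set, which has at most $|\xi|$ elements. A *contour* is a nonempty connected cycle. Each cycle splits uniquely into vertex-disjoint contours, and each contour is traced by a closed walk that uses each of its edges once.

**Definition 2.1.** A *grid* is obtained by marking at least three points on each coordinate circle. It cuts $\mathbb T$ into closed boxes, called *blocks*. An *$\ell$-domain* is a nonempty union $V$ of blocks of a grid whose gaps are all at least $\ell$. Its number of vertices is $|V|$.

For a domain $V$, let $\pi_V(\xi)=e^{-\beta|\xi|}/\Xi_V$ be the Gibbs measure on *all* cycles in $V$. Fix rates $c(h)$ with

$$c(h)=e^{-\beta h}c(-h),\qquad \tfrac12\le c(h)\le1\quad\text{for }h\le0 .$$

The heat-bath and Metropolis rates are examples. Let $\sigma_0$ be a random set of plaquettes satisfying

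$$\mathbb P(A\subset\sigma_0)\le e^{-\beta|A|}\quad\text{for all plaquette sets }A. \tag{2.1}$$

The ground state corresponds to $\sigma_0=\varnothing$.

The *error process* $\sigma^V_t$ starts from $\sigma_0\cap V$, and its *syndrome* is $\xi_t^V=\partial\sigma_t^V$. Each plaquette $p\subset V$ is flipped at rate $c(|\xi+\partial p|-|\xi|)$, where $\xi$ is the current syndrome. We construct these processes for all $V$ from the same rate-one Poisson clocks with uniform marks, independent of $\sigma_0$.

The syndrome is a Markov chain, reversible for $\pi_V$ but not necessarily irreducible. Let $\mu^V_t$ be its law. With $\nabla_pg(\xi)=g(\xi+\partial p)-g(\xi)$, its Dirichlet form satisfies

$$\mathcal E_V(g)\ge\frac14\sum_{p\subset V}\sum_\xi\min\{\pi_V(\xi),\pi_V(\xi+\partial p)\}\,(\nabla_pg(\xi))^2\ge\frac{e^{-4\beta}}4\sum_{p\subset V}\pi_V[(\nabla_pg)^2]. \tag{2.2}$$

For $V=\mathbb T$ we omit the index $V$. The equilibrium law $\pi^0$ of the syndrome is then $\pi$ conditioned on the cycle being a boundary.

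**Definition 2.2.** For a contour $\gamma$ with $|\gamma|<L/10$, choose a plaquette set $F(\gamma)$ in the bounding box of $\gamma$ with $\partial F(\gamma)=\gamma$. If a syndrome $\xi$ has only such contours, let $F(\xi)$ be the sum of their fillings. Otherwise let $F(\xi)$ be any plaquette set with boundary $\xi$. We call $\sigma$ *correctable* if $\sigma+F(\partial\sigma)$ is the boundary of a set of three-dimensional cubes.

For $d=2$ the error process is the stochastic Ising model. For $d=3$ it is the Glauber dynamics of Ising lattice gauge theory on the dual lattice. Our main example is the following.

### 2.2. The toric code

Let $d=4$ and place a qubit on each plaquette. Each edge carries a check, the product of the Pauli operators $\mathsf Z_p$ over the plaquettes containing it. Each three-dimensional cube carries the product of $\mathsf X_p$ over its faces. The Hamiltonian $\mathsf H$ counts the checks with value $-1$. Let $\mathsf P_E$ be its spectral projections, and put $\mathsf O(h)=\sum_E\mathsf P_{E+h}\mathsf O\mathsf P_E$. The single-qubit Davies generator [4] is

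$$\mathcal L\rho=-i[\mathsf H,\rho]+\sum_p\sum_{\mathsf O\in\{\mathsf X_p,\mathsf Z_p\}}\sum_hc(h)\Big(\mathsf O(h)\rho\,\mathsf O(h)^*-\tfrac12\{\mathsf O(h)^*\mathsf O(h),\rho\}\Big).$$

Let $\rho_0$ be any density matrix on the ground space and $\rho_t=e^{t\mathcal L}\rho_0$. If $\rho$ has definite check values, then $\mathcal L\rho=\sum_{p,\mathsf O}c(h)(\mathsf O\rho\mathsf O-\rho)$, where $h$ is the energy change caused by $\mathsf O$. Hence

$$\rho_t=\mathbb E\big[\mathsf X^{\sigma_t}\mathsf Z^{\sigma'_t}\rho_0\,\mathsf Z^{\sigma'_t}\mathsf X^{\sigma_t}\big], \tag{2.3}$$

where $\sigma_t$ and $\sigma_t'$ are independent error processes on $\mathbb T$ and on its dual complex, both started from $\varnothing$.

Put $\mathsf W_{\xi,\xi'}=\mathsf X^{F(\xi)}\mathsf Z^{F(\xi')}$. The decoder $\mathsf{Dec}$ measures the two syndromes $\xi,\xi'$ and applies $\mathsf W_{\xi,\xi'}^*$. The *Gibbs state in the logical sector of $\rho_0$* is

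$$\rho_\beta=\sum_{\xi,\xi'}\pi^0(\xi)\,\pi^0(\xi')\,\mathsf W_{\xi,\xi'}\,\rho_0\,\mathsf W_{\xi,\xi'}^* .$$

### 2.3. Polymers

Fix an integer scale $s$ and a threshold $k$, which will be either $s$ or $\lceil s^{1/(d+1)}\rceil$. A contour is *light* if it has at most $k$ edges, and *heavy* otherwise. Two heavy contours are *linked* if their distance is at most $5s$. A *group* is a nonempty cycle whose contours are all heavy and are connected by links.

A *polymer* is a light contour or a group. It is *small* if it has at most $s$ edges, and *large* otherwise. Two polymers are incompatible, written $\gamma\nsim\gamma'$, if they share a vertex or if both are groups at distance at most $5s$.

Cycles correspond bijectively to compatible families of polymers. Thus $\pi_V$ is a hard-core polymer gas with activities $e^{-\beta|\gamma|}$. Let $S(\xi)$ be the total number of edges in the large polymers of $\xi$.

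### 2.4. Entropies

Let $\mathcal H(\nu;\pi)$ denote relative entropy. We use the entropy inequality

$$\nu(u)\le\mathcal H(\nu;\mu)+\log\mu(e^u). \tag{2.4}$$

For $0<\theta\le\frac12$, $r=1/(1-\theta)$ and $\mu=f\pi$, the variational formula for relative entropy gives

$$\mathcal R_\theta(\mu;\pi):=\sup_\nu\big[\theta\mathcal H(\nu;\pi)-\mathcal H(\nu;\mu)\big]=\log\|f\|_{L^r(\pi)}, \tag{2.5}$$

and the supremum is attained at $\nu=f^r\pi/\pi(f^r)$. This multiple of a Rényi divergence is at least $\theta\mathcal H(\mu;\pi)$. It is nondecreasing in $\theta$ and nonincreasing along the dynamics. By Hölder's inequality,

$$\mu(u)\le e^{\mathcal R_\theta(\mu;\pi)}\,\pi(u)^\theta\qquad\text{for }0\le u\le1. \tag{2.6}$$

**Definition 2.3.** Let $\mathscr L$ be the family of large polymers of a cycle. The *inner entropy* of a probability measure $\nu$ on the cycles in $V$ is

$$\mathcal H^{\rm in}_V(\nu)=\sum_\Gamma\nu(\mathscr L=\Gamma)\;\mathcal H\big(\nu(\,\cdot\,|\mathscr L=\Gamma);\pi_V(\,\cdot\,|\mathscr L=\Gamma)\big).$$

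## 3. Results

Throughout, $\delta=1/(2d)$. The constants $C,C_0,C_1$ depend only on $d$, and $C$ may change from line to line. We assume $\beta\ge\beta_0$ and $s\ge s_0$ for sufficiently large $\beta_0,s_0$ depending only on $d$. The initial condition always satisfies (2.1).

### 3.1. The inner entropy

**Theorem 3.1.** *Let $V$ be an $s^3$-domain. Put $K=\beta e^{Cs}$ if $k=s$, and $K=\exp(C\beta s^{1-\delta})$ if $k=\lceil s^{1/(d+1)}\rceil$. Every probability measure $\nu=g^2\pi_V$ satisfies*

$$\mathcal H_V^{\rm in}(\nu)\le K\mathcal E_V(g)+2se^{-\beta s/2}|V|, \tag{3.1}$$

$$\mathcal H(\nu;\pi_V)\le K\mathcal E_V(g)+2\beta\,\nu(S)+e^{-\beta s/4}|V|. \tag{3.2}$$

The first value of $K$ depends mildly on $\beta$, and will start our induction. The second depends mildly on $s$, and will continue it.

### 3.2. Decay of the entropy density

**Theorem 3.2.** *There are $a,b>0$, depending only on $d$ and $\beta$, such that for all $L\ge3$ and $t\ge1$*

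$$L^{-d}\,\mathcal H(\mu_t;\pi^0)\le b\exp\big(-a\,(\log(t\wedge L))^{1+1/(4d)}\big).$$

By Pinsker's inequality, the entire syndrome is therefore close to equilibrium in total variation after a time $L^{o(1)}$.

### 3.3. Ground state stability

The law of the syndrome does not show whether a logical error occurred on the way to equilibrium. The next theorem excludes this.

**Theorem 3.3.** *For all sufficiently large $L$,*

$$\mathbb P\big(\sigma_t\text{ is correctable for all }t\le e^{\beta L/40}\big)\ge1-e^{-L/\log L}.$$

**Theorem 3.4.** *Consider the four-dimensional toric code, and let $a>0$. For all sufficiently large $L$, every ground state $\rho_0$ and all $t\le e^{\beta L/40}$:*

(a) $\|\mathsf{Dec}(\rho_t)-\rho_0\|_1\le4e^{-L/\log L}$;

(b) *if in addition $t\ge\exp((\log L)^{0.95})$, then $\|\rho_t-\rho_\beta\|_1\le L^{-a}$.*

**Remark 3.5.** Part (a) is the ground state stability asked for in [2]. Part (b) answers the convergence question there with a time $L^{o(1)}$. We do not obtain the polylogarithmic time that [2] proves for the modified dynamics, and the method does not reach the critical temperature.

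## 4. Proofs

### 4.1. Some properties of the polymer gas

For a set $\mathcal Q$ of polymers, let $\Xi(\mathcal Q)$ and $\pi_{\mathcal Q}$ be the partition function and the law of the gas restricted to $\mathcal Q$. Let $1_\gamma$ indicate that $\gamma$ is a polymer of the configuration, and put $\nabla_\gamma g(\xi)=g(\xi+\gamma)-g(\xi)$. Order the vertices, and call the first vertex of a polymer its *root*. Polymers with the same root are incompatible.

A polymer with $n$ edges can be traced by a closed walk with $n$ lattice steps and at most $2n/k$ jumps of length at most $5s$. Since $k\ge\log s$, at most $C^n$ such polymers contain a given vertex. Their diameter is at most $6sn$. As groups have more than $k$ edges and $(10s+1)^d\le C^k$, it follows that

$$\sum_{\gamma'\nsim\gamma}e^{-(\beta/2-1)|\gamma'|}\le\frac{|\gamma|}2,\qquad\sum_{\gamma'\text{ large}:\ y\in[\gamma']}e^{-\beta|\gamma'|/2}\le e^{-\beta s/4}. \tag{4.1}$$

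In the first inequality, $\gamma$ may also be a single vertex, regarded as a polymer of size one and activity zero.

A *cluster* is a set $\mathcal C$ of polymers with connected incompatibility graph. Let $\|\mathcal C\|$ be the sum of their sizes. By (4.1), the theorem of Kotecký and Preiss [15] applies and gives

$$\log\Xi(\mathcal Q)=\sum_{\mathcal C\subset\mathcal Q}\Phi(\mathcal C),\qquad\sum_{\mathcal C\nsim\gamma}|\Phi(\mathcal C)|\,e^{\beta\|\mathcal C\|/2}\le|\gamma|. \tag{4.2}$$

Here $\Phi(\mathcal C)$ depends only on the activities and incompatibilities within $\mathcal C$.

The next lemma is a standard fact about birth-and-death dynamics of contours; compare [7].

**Lemma 4.1.** *For every $\mathcal Q$ and $g$, we have $\operatorname{Var}_{\pi_{\mathcal Q}}(g)\le2\sum_{\gamma\in\mathcal Q}\pi_{\mathcal Q}[1_\gamma(\nabla_\gamma g)^2]$.*

*Proof.* The sum is the Dirichlet form of the reversible chain in which polymers die at rate one and are born, when compatible, at rate $e^{-\beta|\gamma|}$. Measure the distance between two families by the total size of their symmetric difference. This is a path metric, so a nonconstant eigenfunction attains its Lipschitz constant at two families differing in one polymer $\gamma$. Under the basic coupling, their distance has drift at most $-|\gamma|+\sum_{\gamma'\nsim\gamma}e^{-\beta|\gamma'|}|\gamma'|\le-|\gamma|/2$. Applying the coupled generator to the difference of the two values of the eigenfunction shows that the spectral gap is at least $1/2$. ∎

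### 4.2. Removing small polymers

Let $V$ be an $s^3$-domain, and put $\mathcal D_\gamma(g)=\pi_V[1_\gamma(\nabla_\gamma g)^2]$. The aim of this subsection is the following comparison, which we prove by canonical paths.

**Proposition 4.2.** *The sum of $\mathcal D_\gamma(g)$ over all small polymers is at most $e^{Cs}\mathcal E_V(g)$ if $k=s$, and at most $\exp(C\beta s^{1-\delta})\mathcal E_V(g)$ if $k=\lceil s^{1/(d+1)}\rceil$.*

A box of radius $20s^2$ meets at most one grid hyperplane in each direction. Inside such a box, and in suitable coordinates, $V$ therefore agrees with a union $\mathbb O$ of closed orthants of $\mathbb Z^d$.

**Lemma 4.3.** (a) *Any two vertices of $\mathbb O$ are joined in $\mathbb O$ by a path whose length is their $\ell^1$-distance.*

(b) *Let $\chi$ be the sum of the edges of a closed walk of length $n$ in $\mathbb O$. Then $\chi$ can be reduced to $0$ by at most $n^2$ flips of plaquettes of $\mathbb O$ within the bounding box of the walk, with all intermediate cycles of size at most $n$.*

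(c) $\sum_{\gamma\text{ light}}\mathcal D_\gamma(g)\le e^{Ck}\mathcal E_V(g)$.

*Proof.* (a) Choose an orthant of $\mathbb O$ containing each vertex. First move to zero the coordinates in which these orthants differ. Then continue inside the second orthant.

(b) Take a coordinate $x_i$ that is not constant along the walk. By symmetry, assume that its maximum is positive. Consider a step up to the maximal level, the subsequent steps within that level, and the next step down. Exchange the upward step successively with each step within the level. Each exchange flips a plaquette of $\mathbb O$ and preserves the length of the walk. The upward and downward steps then cancel. Repeat.

(c) Let $\gamma=\gamma_0,\gamma_1,\ldots,0$ be the sequence from (b). If $\gamma$ is a contour of $\xi$, then $|\xi+\gamma+\gamma_i|\le|\xi|$, so every cycle on this path from $\xi$ to $\xi+\gamma$ has probability at least $\pi_V(\xi)$. For fixed $\gamma$ and $i$, the map $\xi\mapsto\xi+\gamma+\gamma_i$ is injective. Each plaquette is used by at most $e^{Ck}$ pairs $(\gamma,i)$. The claim follows from the Cauchy–Schwarz inequality and the first bound in (2.2). ∎

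For groups, the same argument would cost $e^{Cs}$, which is too much. We therefore average over the nearby light contours and shrink the group along a random path.

**Lemma 4.4.** *Let $k=\lceil s^{1/(d+1)}\rceil$, and let $B$ be the box of radius $20s^2$ around a vertex $x$. Suppose $g$ does not change when light contours inside $B$ are erased. Then*

$$\sum_{\gamma}\mathcal D_\gamma(g)\le e^{C(\beta+\log s)s/k}\sum_{p\subset B\cap V}\pi_V[(\nabla_pg)^2],$$

*where the sum on the left runs over the small groups rooted at $x$.*

*Proof. Step 1: Effective weights.* A cycle having such a group $\gamma$ is uniquely of the form $\Gamma+\gamma+\omega$, where $\omega$ consists of its light contours inside $B$. Note that $\operatorname{dist}(\Gamma,\gamma)>5s$.

Fix $\Gamma$, and let $\mathcal Q$ be the set of light contours in $B\cap V$ that avoid $[\Gamma]$. For a cycle $\eta$ in $B\cap V$ that avoids $[\Gamma]$, let $\Omega_\eta$ be the set of cycles $\Gamma+\eta+\omega$, where $\omega$ is a compatible family from $\mathcal Q$ avoiding $[\eta]$. On $\Omega_\eta$, the function $g$ has a constant value $G(\eta)$, which depends only on the heavy contours of $\eta$. Put $w(\eta)=\pi_V(\Omega_\eta)$. We have to bound the sum over $\Gamma$ of

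$$\sum_\gamma w(\gamma)\,(G(\gamma)-G(0))^2, \tag{4.3}$$

where $\gamma$ runs over the small groups rooted at $x$ with $\operatorname{dist}(\Gamma,\gamma)>5s$.

By (4.2), $w(\eta)=w(0)\,e^{-\beta|\eta|-U(\eta)}$, where $U(\eta)$ is the sum of $\Phi(\mathcal C)$ over the clusters in $\mathcal Q$ whose vertex set $[\mathcal C]$ meets $[\eta]$. Adding or removing one vertex changes this sum by at most one. We also write

$$U(\eta)=\sum_{y\in[\eta]}U_y(\eta),\qquad U_y(\eta)=\sum_{\mathcal C\subset\mathcal Q:\ y\in[\mathcal C]}\frac{\Phi(\mathcal C)}{\#([\mathcal C]\cap[\eta])}.$$

Then $|U_y|\le1$, and the clusters of diameter above $\rho$ contribute at most $2^{-\rho}$ to $U_y$.

*Step 2: Two moves.* Let $\zeta\ne0$ be a cycle in $\mathbb O$ with $n\le s$ edges and only heavy contours. We define a random shorter cycle $\tilde\zeta$.

Suppose that $\zeta$ contains a walk of $k$ distinct edges whose ends have $\ell^1$-distance at most $k/2$. Choose one by a fixed rule, close it by Lemma 4.3(a), and add the resulting closed walk $\chi$ to $\zeta$. This *shortcut* reduces the size by at least $k/2$.

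Otherwise we use a *slab*, that is, a set $\Lambda=\{a\le x_i\le a+1\}$ with $a\in\mathbb Z$. Let $v(\Lambda)$ be the number of edges of $\zeta$ that cross it. For a vertex set $\Sigma$, put

$$M(\Sigma)=\sum_{y\in[\zeta]}2^{-\operatorname{dist}(y,\Sigma)}.$$

Call $\Lambda$ *admissible* if $v(\Lambda)\le4n/k$ and $M(\Lambda)\le64d\,v(\Lambda)$.

At least $n/16$ edges cross admissible slabs. Indeed, $\zeta$ contains at least $n/(2k)$ edge-disjoint walks of $k$ distinct edges. Each crosses more than $k/2$ different slabs, and fewer than $k/4$ slabs have $v>4n/k$. So at least $n/8$ edges cross slabs with $v\le4n/k$. Since $\sum_\Lambda M(\Lambda)\le4dn$, at most $n/16$ edges cross slabs with $M>64dv$.

Choose one of the edges that cross admissible slabs uniformly at random. Its slab $\Lambda$ is then selected with probability at most $16v(\Lambda)/n$. Suppose $a\ge0$; the case $a<0$ is the mirror image. Let $\zeta^-$ and $\zeta^+$ be the parts of $\zeta$ in $\{x_i\le a\}$ and in $\{x_i\ge a+1\}$, and let $\vartheta$ be the translation that lowers $x_i$ by one. The *collapse* of $\Lambda$ gives the cycle $\tilde\zeta=\zeta^-+\vartheta\zeta^+$. It lies in $\mathbb O$ and has at most $n-v(\Lambda)$ edges.

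In either case, let $\zeta'$ be the sum of the heavy contours of $\tilde\zeta$, and let $Q(\zeta,\zeta')$ be the resulting transition probability. Let $\mathcal A$ consist of the groups in (4.3) and all cycles reachable from them. A move keeps the cycle within distance $2(|\zeta|-|\zeta'|)$ of its previous position. Hence all members of $\mathcal A$, and all intermediate cycles used below, lie within distance $3s$ of an initial group. In particular, they are more than $2s$ away from $\Gamma$ and from the complement of $B$.

We also need partial collapses. For $A\subset\zeta^+$, let $\zeta_A$ be obtained from $\zeta$ by flipping the plaquettes that the edges of $A$ sweep out under $\vartheta$. These plaquettes lie in $\mathbb O$, and edges in direction $i$ contribute none. Then

$$\zeta_A=(\zeta\setminus A)+\vartheta A+\sum_{y\in\partial A}\{y,\vartheta y\},\qquad\zeta_{\zeta^+}=\tilde\zeta .$$

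Call $\Sigma\supset\Lambda$ a *seam* for $A$ if, in every box disjoint from $\Sigma$, either all or none of the edges of $\zeta$ belong to $A$. For such a set,

$$\#\partial A\le CM(\Sigma),\qquad|U(\zeta_A)-U(\zeta)|\le CM(\Sigma)+C. \tag{4.4}$$

To see this, let $y\in[\zeta]$ have distance $\rho\ge5$ from $\Sigma$. Then $y\notin\partial A$. Put $y'=\vartheta y$ if the edges at $y$ belong to $A$, and $y'=y$ otherwise. Up to distance $\min(\rho-4,s)$, the pair $([\zeta_A],\mathcal Q)$ seen from $y'$ coincides with $([\zeta],\mathcal Q)$ seen from $y$. Here we use that the cross-sections of $\mathbb O$ at all positive levels of $x_i$ are equal. Hence

$$|U_{y'}(\zeta_A)-U_y(\zeta)|\le C(2^{-\rho}+2^{-s}).$$

The map $y\mapsto y'$ is injective, and it leaves at most $CM(\Sigma)$ vertices of either cycle unmatched. Summing over $y$ proves (4.4).

*Step 3: The moves do not accumulate weight.* We claim that

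$$\sum_{\zeta\in\mathcal A}w(\zeta)Q(\zeta,\zeta')\le\tfrac14w(\zeta')\qquad\text{for }\zeta'\in\mathcal A\setminus\{0\}. \tag{4.5}$$

Put $D=|\zeta|-|\zeta'|\ge1$. The discarded light contours have at most $D$ edges. For a shortcut, $k\le2D$. For a collapse, $M(\Lambda)\le CD$, and $\Lambda$ is a seam for $\zeta^+$. In both cases $|U(\zeta)-U(\zeta')|\le CD$, and thus

$$w(\zeta)\le e^{-(\beta-C)D}w(\zeta').$$

So it suffices to show, for given $\zeta'$ and $D$, that $\sum_\zeta Q(\zeta,\zeta')\le C^D$. We use the standard bound $C^m$ on the number of edge sets of size at most $m$ all of whose components meet a given set of at most $m$ vertices.

Consider shortcuts. Each discarded contour meets the walk $\chi$, since otherwise it would be a light contour of $\zeta$. Hence $\zeta+\zeta'$ is contained in a connected set of at most $CD$ edges of $B$. This leaves at most $s^CC^D$ choices, and $s^C\le C^D$ because $D\ge k/2$.

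Consider next the collapse of a given slab $\Lambda$, and let $\Pi=\{x_i=a\}$ be its image. Let $R$ consist of the edges of $\zeta$ that lie in $\Lambda$ or are mapped into a discarded contour. Then $|R|\le CD$. The edges of $\zeta\setminus R$ correspond bijectively to the edges of $\zeta'$ not contained in $\Pi$. So $R$ determines $\zeta$.

Let $T$ be the set of vertices of $\Lambda$ that are mapped to $[\zeta']\cap\Pi$. This set is determined by $\zeta'$ and $\Lambda$, and $\#T\le2M(\Lambda)\le CD$. At a vertex outside $\Lambda$, either all or none of the edges of $\zeta$ belong to $R$. Therefore each component of $R$ either meets $T$ or is an entire contour of $\zeta$. There are at most $CD/k$ components of the second kind, and their roots can be chosen in at most $s^{CD/k}\le C^D$ ways. So there are at most $C^D$ possibilities for $R$.

It remains to sum over the slabs. At most $2d|\zeta'|$ slabs have $T\ne\varnothing$, and each is selected with probability at most $16D/|\zeta'|$. If $T=\varnothing$, then $R$ contains an entire contour, so that $D\ge k/C$. In this case the total number of slabs meeting $B$ is itself at most $C^D$. This proves (4.5).

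Now apply the triangle inequality in $L^2(w\otimes Q)$ to

$$G(\zeta)-G(0)=[G(\zeta)-G(\zeta')]+[G(\zeta')-G(0)].$$

By (4.5), the norm of the last term is at most half that of the left-hand side. Consequently, (4.3) is at most

$$4\sum_{\zeta\in\mathcal A\setminus\{0\}}\sum_{\zeta'}w(\zeta)Q(\zeta,\zeta')\,(G(\zeta)-G(\zeta'))^2. \tag{4.6}$$

*Step 4: Realising a move by flips.* Recall that $G(\zeta')=G(\tilde\zeta)$. For each move we construct a path $\zeta=\eta_0,\ldots,\eta_m=\tilde\zeta$ of $m\le s^2$ plaquette flips with the following properties:

- (i) $w(\zeta)\le e^{C\beta s/k}w(\eta_l)$ for all $l$;
- (ii) each $\eta_l$ has at most $Cs/k$ contours;
- (iii) a given cycle occurs as $\eta_l$ for at most $s^{Cs/k}$ choices of $\zeta$, the move and $l$.

For a shortcut, apply Lemma 4.3(b) to $\chi$. Each $\eta_l$ then differs from $\zeta$ in at most $3k\le Cs/k$ edges. Since $\zeta$ has at most $s/k$ contours, all three properties follow.

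For a collapse, tile $\mathbb Z^d$ by cubes of side $k$, and let $\Sigma_0$ be the set of vertices adjacent to another cube. By averaging over translates, we can choose the tiling so that $M(\Sigma_0)\le Cs/k$. Order the cubes lexicographically, and order the edges of $\zeta^+$ according to the cube containing their lower endpoint. The path consists of the cycles $\zeta_A$, where $A$ runs through the initial segments, with repetitions omitted.

The union $\Sigma$ of $\Lambda$, $\Sigma_0$ and the cube currently being treated is a seam for $A$. By admissibility, and since $k^d\le Cs/k$, we have $M(\Sigma)\le Cs/k$. So (4.4) gives (i).

Delete from $\zeta$ the at most $Cs/k$ edges with an endpoint within distance four of $\Sigma$, and apply $\vartheta$ to the remaining edges of $A$. The resulting set $\zeta^\circ$ differs from $\zeta_A$ in at most $Cs/k$ edges. It has at most $Cs/k$ components, because each remaining component is moved rigidly. This gives (ii). No remaining edge leaves its cube or crosses $\Lambda$. Hence the translation can be undone once the slab, the tiling and the current cube are known. So $\zeta$ is determined by $\zeta_A$, these data and a list of at most $Cs/k$ edges of $B$. This gives (iii).

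Suppose $\eta_{l+1}=\eta_l+\partial p$. Conditionally on $\Omega_{\eta_l}$, the family $\omega$ avoids the four vertices of $p$ with probability at least $1/2$. In this case, flipping $p$ leads into $\Omega_{\eta_{l+1}}$. Therefore

$$w(\eta_l)\,(G(\eta_{l+1})-G(\eta_l))^2\le2\,\pi_V\big[(\nabla_pg)^2;\Omega_{\eta_l}\big].$$

Insert this into (4.6), using (i) and the Cauchy–Schwarz inequality, and sum over $\Gamma$.

It remains to count how often a given cycle $\xi$ appears. If $\xi\in\Omega_{\eta_l}$, then $\eta_l$ is a sum of contours of $\xi$ inside $B$. By (ii), there are at most $s^{Cs/k}$ choices for it. The pair $(\xi,\eta_l)$ determines $\Gamma$, and (iii) bounds the remaining choices. The lemma follows. ∎

*Proof of Proposition 4.2.* If $k=s$, all small polymers are light, and Lemma 4.3(c) applies.

Otherwise fix $x$ and $B$ as in Lemma 4.4. Let $\bar g$ be the conditional expectation of $g$ given all contours except the light ones inside $B$, and put $u=g-\bar g$. By Lemma 4.1,

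$$\pi_V[u^2]\le2\sum_{\gamma\text{ light},\ \gamma\subset B}\mathcal D_\gamma(g).$$

At most one polymer rooted at $x$ is present, and the activities of such polymers sum to at most one. So the sum of $\mathcal D_\gamma(u)$ over the groups rooted at $x$ is at most $4\pi_V[u^2]$. Also, $\pi_V[(\nabla_pu)^2]\le4e^{4\beta}\pi_V[u^2]$.

Apply Lemma 4.4 to $\bar g=g-u$, and use $\mathcal D_\gamma(g)\le2\mathcal D_\gamma(\bar g)+2\mathcal D_\gamma(u)$. Sum over $x$, and use (2.2) and Lemma 4.3(c). The resulting constant is $e^{C(\beta+\log s)s/k}$. It is at most $\exp(C\beta s^{1-\delta})$ because $\delta<1/(d+1)$. ∎

### 4.3. On the inner entropy

*Proof of Theorem 3.1.* We use the chain rule, in the manner of Lu and Yau [16]. Condition on $\mathscr L=\Gamma$, and write $\nu'$ and $\pi'$ for the conditioned measures. Then $\pi'=\pi_{\mathcal Q}$, where $\mathcal Q$ is the set of small polymers compatible with $\Gamma$.

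Let $X_x$ be the small polymer rooted at $x$, or $\varnothing$ if there is none. Let $I_x$ be the set of vertices $y\ge x$ within distance $s^3$ of $x$, and put $X^x=(X_y)_{y\notin I_x}$. Given $X^x$, the remaining polymers form a gas on some $\mathcal Q'\subset\mathcal Q$. For $\gamma\in\mathcal Q'$ rooted at $x$,

$$\pi'(X_x=\gamma\,|\,X^x)=\exp\Big(-\beta|\gamma|-\sum_{\mathcal C\subset\mathcal Q',\ \mathcal C\nsim\gamma}\Phi(\mathcal C)\Big).$$

The analogous formula for $X_x=\varnothing$ involves the clusters containing a polymer rooted at $x$.

Change $X^x$ while keeping $X_{<x}$ fixed. This affects only polymers rooted more than $s^3$ away from $x$. A cluster with $\|\mathcal C\|<s$ has diameter at most $11s^2$, so only clusters with $\|\mathcal C\|\ge s$ can enter or leave the sum above. By (4.2) and averaging,

$$\pi'(X_x|X_{<x})\ge\exp(-2se^{-\beta s/2})\,\pi'(X_x|X^x).$$

Since conditioning reduces Shannon entropy, we obtain

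$$\mathcal H(\nu';\pi')=\sum_x\nu'\Big[\log\frac{\nu'(X_x|X_{<x})}{\pi'(X_x|X_{<x})}\Big]\le\sum_x\nu'\Big[\mathcal H\big(\nu'(\cdot|X^x);\pi'(\cdot|X^x)\big)\Big]+2se^{-\beta s/2}|V|.$$

Every probability measure with smallest atom $\pi_*$ satisfies

$$\operatorname{Ent}(g^2)\le(2+\log(1/\pi_*))\operatorname{Var}(g),$$

where $\operatorname{Ent}(f)=\mathbb E[f\log(f/\mathbb Ef)]$; see [6], Corollary A.4. For $\pi'(\cdot|X^x)$ we have $\log(1/\pi_*)\le\beta s^C$. Apply this and Lemma 4.1, and average over $\Gamma$. The result is

$$\mathcal H_V^{\rm in}(\nu)\le\beta s^C\sum_{\gamma\text{ small}}\mathcal D_\gamma(g)+2se^{-\beta s/2}|V|.$$

Proposition 4.2 now gives (3.1).

The difference $\mathcal H(\nu;\pi_V)-\mathcal H_V^{\rm in}(\nu)$ is the relative entropy of the laws of $\mathscr L$. It is at most $-\sum_\Gamma\nu(\mathscr L=\Gamma)\log\pi_V(\mathscr L=\Gamma)$. Writing $|\Gamma|$ for the number of edges of $\Gamma$, we have $\pi_V(\mathscr L=\Gamma)=e^{-\beta|\Gamma|}\Xi(\mathcal Q)/\Xi_V$. By (4.1),

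$$\frac{\Xi_V}{\Xi(\mathcal Q)}\le\prod_{\gamma\notin\mathcal Q}(1+e^{-\beta|\gamma|})\le\exp\big(|\Gamma|+e^{-\beta s/2}|V|\big).$$

So the difference is at most $(\beta+1)\nu(S)+e^{-\beta s/2}|V|$, and (3.2) follows. ∎

### 4.4. Decay of the entropy density

We alternate two estimates. A small entropy density makes large polymers rare for a long time. While they are rare, Theorem 3.1 lowers the entropy density further. Inductions over space and time scales are familiar in coarsening problems; see [9]. We begin with a multiplicative form of the finite speed of propagation.

**Lemma 4.5.** *Let $V$ be a union of blocks of a grid with gaps in $[\ell,2\ell)$, where $\ell\ge C_1(t\vee1)$. Let $Y\subset V$ consist of $m$ blocks, and let the event $E$ depend only on the edges in $Y$. Suppose that $\mu_t^{V'}(E)\le e^{n}q$ whenever $V'$ is a union of $n$ blocks with $Y\subset V'\subset V$. Then $\mu_t^V(E)\le e^{Cm}\sqrt q$.*

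*Proof.* A *chain* is a sequence of distinct plaquettes, consecutive ones sharing an edge, whose clocks ring at decreasing times in $[0,t]$. Call a block *fast* if a chain of $n_0=\lfloor\ell/4\rfloor$ plaquettes starts from a plaquette meeting it. For large $C_1$, this has probability at most $C\ell^d(Ct)^{n_0}/n_0!\le e^{-\ell}$. Call two blocks neighbours if they intersect. For blocks that are pairwise not neighbours, the events of being fast are independent.

Let $\mathcal W$ be the smallest set of blocks that contains all neighbours of the blocks of $Y$ and all neighbours of its own fast members. By induction along the chain, each plaquette of a chain starting at $Y$ lies within distance $\ell/4$ of $Y$ or of a fast member of $\mathcal W$. Hence every block that meets this plaquette, or an adjacent one, belongs to $\mathcal W$. It follows that $\xi_t^V=\xi_t^{V_{\mathcal W}}$ on $Y$, where $V_W$ is the union of the blocks of $V$ that belong to $W$. By the Cauchy–Schwarz inequality,

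$$\mu_t^V(E)\le\sum_W\mathbb P(\mathcal W=W)^{1/2}\,\big(e^{\#W}q\big)^{1/2}.$$

Every component of $\mathcal W$ meets $Y$, so there are at most $C^n$ possible sets $W$ of $n$ blocks. If $n\ge2\cdot3^dm$, then $\mathcal W=W$ forces at least $n/(2\cdot9^d)$ fast blocks in $W$ that are pairwise not neighbours. This has probability at most $2^n\exp(-\ell n/(2\cdot9^d))$. The sum is thus at most $e^{Cm}\sqrt q$. ∎

We now fix the scales. With an integer $j_0$ to be chosen, put

$$\theta_j=\tfrac19\,32^{-j},\qquad s_j=32^{4d(j+j_0)},\qquad\varepsilon_0=e^{-\beta/4},\qquad\varepsilon_j=\exp(-\beta s_j^{1-\delta/2})\quad(j\ge1).$$

At the scale $s_1$ we take $k=s_1$, and at later scales $k=\lceil s_j^{1/(d+1)}\rceil$. Let $K_j\ge s_j^3$ be the corresponding constants in Theorem 3.1. Set $t_0=0$, $\ell_0=1$ and

$$t_j=t_{j-1}+\beta s_jK_j,\qquad\ell_j=\lceil C_1t_j\rceil .$$

Then $\ell_1\le\beta^2e^{Cs_1}$. Moreover, if $\beta$ is large in terms of $j_0$, then $\ell_j\le\exp(C\beta s_j^{1-\delta})$ for all $j\ge1$. Note that $s_j^{\delta/2}=32^{j+j_0}$. Choosing first $j_0$ and then $\beta_0$ large, we therefore have, for all $j\ge0$,

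$$(2\ell_{j+1})^d\,\varepsilon_j\le1,\qquad\theta_js_{j+1}\ge32^{j_0}s_{j+1}^{1-\delta/2}. \tag{4.7}$$

**Proposition 4.6.** *For all $j\ge0$, all $\ell_j$-domains $V$ and all $t\ge t_j$,*

$$\mathcal R_{\theta_j}(\mu_t^V;\pi_V)\le\varepsilon_j|V|.$$

*Proof.* It suffices to consider $t=t_j$. Let $f_t$ be the density of $\mu_t^V$. For $j=0$ we have $r=9/8$. Since $f_0\le1/\pi_V$ and $|\xi_0^V|\le4|\sigma_0\cap V|$, condition (2.1) gives

$$\pi_V(f_0^{9/8})\le\Xi_V^{1/8}\,\mathbb E\,e^{\beta|\sigma_0\cap V|/2}\le\Xi_V^{1/8}(1+e^{-\beta/2})^{d^2|V|}.$$

As $\log\Xi_V\le e^{-\beta}|V|$, the claim holds for $j=0$.

Assume the claim for $j$. Write $\theta=\theta_j$, $s=s_{j+1}$, $\ell=\ell_{j+1}$, $K=K_{j+1}$ and $\lambda=\beta\theta/8$. Let $V$ be an $\ell$-domain, and refine its grid so that all gaps lie in $[\ell,2\ell)$. Let $t\in[t_j,t_{j+1}]$.

*Part 1: Large polymers are rare.* For a union $Y$ of $m$ blocks of $V$, let $E_{Y,n}$ be the event that the syndrome contains, as a subset, a cycle in $Y$ that has $n$ edges and only large polymers. Let $Y\subset V'\subset V$ be a union of blocks. For a cycle $\varphi$ in $Y$, the injection $\xi\mapsto\xi+\varphi$ shows that $\pi_{V'}(\varphi\subset\xi)\le e^{-\beta|\varphi|}$. By (4.1), (4.7) and $e^{-\beta s/4}\le\varepsilon_j$,

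$$\pi_{V'}(E_{Y,n})\le e^{-\beta n/2}\prod_{\gamma\subset Y\text{ large}}(1+e^{-\beta|\gamma|/2})\le e^{-\beta n/2+m}.$$

The induction hypothesis applies to $V'$. Together with (2.6) and (4.7), it verifies the assumption of Lemma 4.5 with $q=e^{\theta(m-\beta n/2)}$. Hence

$$\mu_t^V(E_{Y,n})\le e^{Cm-2\lambda n}. \tag{4.8}$$

A large group with $n$ edges meets at most $C(1+sn/\ell)\le C_0n/s$ blocks. So $S=n\ge1$ implies $E_{Y,n}$ for some $Y$ with $m\le C_0n/s$. Summing (4.8) gives

$$\mu_t^V(e^{\lambda S})\le1+\sum_{Y\ne\varnothing}e^{Cm}\sum_{n\ge ms/C_0}e^{-\lambda n}\le\Big(1+e^C(1+\lambda^{-1})\,\varepsilon'\Big)^{|V|/\ell^d},$$

where $\varepsilon'=e^{-\lambda s/C_0}$. Since $\lambda^{-1}\le s$ and $\ell\ge s^3$, we conclude that

$$\log\mu_t^V(e^{\lambda S})\le\varepsilon'|V|. \tag{4.9}$$

*Part 2: The entropy decreases.* Put $\theta'=\theta/32$, $r=1/(1-\theta')$ and $\psi(t)=\mathcal R_{\theta'}(\mu_t^V;\pi_V)$. Let $\nu=g^2\pi_V$ be the maximiser in (2.5), so that $g^2=f_t^r/\pi_V(f_t^r)$. Write $H=\mathcal H(\nu;\pi_V)$.

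As in Gross's argument [14], we differentiate $\log\|f_t\|_r$ and use

$$(a^{r-1}-b^{r-1})(a-b)\ge\frac{4(r-1)}{r^2}(a^{r/2}-b^{r/2})^2\qquad(a,b\ge0).$$

This gives $\psi'(t)\le-2\theta'\mathcal E_V(g)$.

Since $\psi=\theta'H-\mathcal H(\nu;\mu_t^V)\ge0$, both $\psi$ and $\mathcal H(\nu;\mu_t^V)$ are at most $\theta'H$. Also, $2\beta/\lambda=1/(2\theta')$. So (2.4) and (4.9) imply

$$2\beta\,\nu(S)\le\frac H2+\frac{\varepsilon'|V|}{2\theta'}.$$

The contribution of the large polymers to (3.2) can thus be absorbed into its left-hand side. We obtain

$$\psi(t)\le\theta'H\le2\theta'K\mathcal E_V(g)+2\varepsilon'|V|\le-K\psi'(t)+2\varepsilon'|V|.$$

By the induction hypothesis, $\psi(t_j)\le|V|$. Hence $\psi(t_{j+1})\le(e^{-\beta s}+2\varepsilon')|V|\le3\varepsilon'|V|$. For large $j_0$, this is at most $\varepsilon_{j+1}|V|$ by (4.7). ∎

*Proof of Theorem 3.2.* Let $j$ be maximal with $3\ell_j\le t\wedge L$, or $j=0$ if there is no such index. Then $\mathbb T$ is an $\ell_j$-domain and $t\ge t_j$. Since $\mu_t$ is supported on boundaries, Proposition 4.6 gives

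$$\mathcal H(\mu_t;\pi^0)\le\mathcal H(\mu_t;\pi)\le L^d\varepsilon_j/\theta_j .$$

If $j=0$, then $t\wedge L$ is bounded, and the claim holds for large $b$. For $j\ge1$ we have $\varepsilon_j/\theta_j\le\varepsilon_j^{1/2}$ and $\log(t\wedge L)\le\log(3\ell_{j+1})\le C\beta s_j^{1-\delta}$. The theorem follows because $(1-\delta)(1+\delta/2)\le1-\delta/2$. ∎

### 4.5. Stability and convergence within a logical sector

*Proof of Theorem 3.3.* Let $\mathcal B$ be the set of cycles having a contour with at least $L/10$ edges, and let $\tau$ be the time at which the syndrome first enters $\mathcal B$.

We first reduce the claim to a bound on $\tau$. Split $\sigma_0$ into components of plaquettes connected through shared vertices. By (2.1), all components have fewer than $L/40$ plaquettes, except with probability at most $CL^d(Ce^{-\beta})^{L/40}$. In that case, each component together with the fillings of its boundary contours is a two-dimensional cycle inside a box, and hence a boundary. So $\sigma_0$ is correctable.

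Suppose a flip of $p$ takes $\xi$ to $\xi'$, and neither belongs to $\mathcal B$. Only contours that meet $p$ change. Thus $p+F(\xi)+F(\xi')$ is a two-dimensional cycle in a box of side less than $L/2$, and is again a boundary. Correctability therefore persists until time $\tau$.

The total jump rate is at most $N=d^2L^d$. After time $\tau$, the chain stays put for a time $1/N$ with probability at least $1/e$. Hence, for any initial law,

$$\mathbb P(\tau\le T)\le eN\int_0^{T+1}\mathbb P(\xi_t\in\mathcal B)\,dt. \tag{4.10}$$

Let $J\ge1$ be minimal with $\varepsilon_JL^d\le1$. Then $s_{J+1}^{1-\delta/2}=O(\log L)$. It follows that $\ell_{J+1}=L^{o(1)}$ and, for large $L$, that $\theta_J\ge(\log L)^{-1/4}$.

Let $j\le J$ and $t\in[t_j,t_{j+1}]$, and use the notation of the preceding proof with $V=\mathbb T$. A contour with $n\ge L/10$ edges is by itself a large group. It lies in a connected set of at most $C_0n/s$ blocks, and there are at most $L^de^{Cn/s}$ such sets. By (4.8), and since $\lambda s$ is large by (4.7),

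$$\mu_t(\mathcal B)\le L^d\sum_{n\ge L/10}e^{Cn/s-2\lambda n}\le\exp\big(-L/\sqrt{\log L}\,\big).$$

So (4.10) gives $\mathbb P(\tau\le t_J)\le L^C\exp(-L/\sqrt{\log L})$.

For later times, let $u(\xi)$ be the probability of entering $\mathcal B$ within time $e^{\beta L/40}$ from $\xi$. The Peierls bound gives $\pi(\mathcal B)\le e^{-\beta L/20}$. Applying (4.10) to the stationary chain, we find $\pi(u)\le e^{-\beta L/50}$ for large $L$. By Proposition 4.6 and (2.6),

$$\mu_{t_J}(u)\le e\,\pi(u)^{\theta_J}\le\exp\big(-L/\sqrt{\log L}\,\big).$$

For large $L$, the three error probabilities sum to at most $e^{-L/\log L}$. ∎

*Proof of Theorem 3.4.* By Theorem 3.3, both $\sigma_t$ and $\sigma_t'$ in (2.3) are correctable, except with probability at most $2e^{-L/\log L}$. In that case $\mathsf X^{\sigma_t}\mathsf Z^{\sigma_t'}$ equals $\mathsf W_{\xi_t,\xi_t'}$ times a product of checks, up to a sign. The checks act trivially on the ground space. This proves (a). It also shows that

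$$\|\rho_t-\rho_\beta\|_1\le4e^{-L/\log L}+4\|\mu_t-\pi^0\|_{\rm TV}.$$

For $d=4$ the exponent in Theorem 3.2 is $17/16$, and $0.95\cdot17/16>1$. By Pinsker's inequality, the last term decays faster than any power of $L$ when $t\ge\exp((\log L)^{0.95})$. This proves (b). ∎
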